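# The splitting fields of association schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1980 Norton asked whether the eigenvalues of a commutative association scheme always lie in a cyclotomic field. We show that they do not, and we determine exactly which fields occur. A number field is the splitting field of a commutative scheme if and only if it is Galois over $\mathbb Q$ and is totally real or CM. More generally, every finite-dimensional $\mathbb Q$-algebra with a positive involution is, after adding direct factors $\mathbb Q$, the adjacency algebra of a scheme. We also give an explicit symmetric scheme on 165 points with noncyclotomic eigenvalues.

## 1. Introduction

An *association scheme* $S$ on a finite set $X$ is a partition of $X\times X$ that contains the diagonal, is closed under transposition, and whose adjacency matrices span an algebra $\mathbb QS$ over $\mathbb Q$. Its *rank* is $|S|$. It is *commutative* if $\mathbb QS$ is commutative, and *symmetric* if all its relations are symmetric. The *splitting field* of a commutative scheme is the field generated by the eigenvalues of its adjacency matrices.

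Schemes generalize finite groups, and a central aim of the subject is to find out which theorems on groups extend to them. Vasil'ev and Zieschang [12] extended Hall's theorems, following earlier extensions of the Jordan–Hölder, Sylow and Schur–Zassenhaus theorems. A long-standing open case is the fact that the character values of a finite group are cyclotomic.

> **Question** (Norton, 1980; see Bannai and Ito [1, p. 123]). Is the splitting field of every commutative association scheme contained in a cyclotomic field?

**Previous results.** The answer is yes for Schurian schemes, for schemes that are both P- and Q-polynomial, and, by work of Herman and Rahnamai Barghi, for quasi-thin schemes; see the introduction of [6]. Munemasa [9] proved that the automorphisms of the splitting field fixing all Krein parameters are central in its Galois group. So the answer is also yes when the Krein parameters are rational.

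Herman and Maleki [6] proved that the answer is yes in rank 4 and for nonsymmetric schemes of rank 5. They found feasible noncyclotomic parameter sets in rank 5, but no scheme realizing one. In [7] they list as open whether the character values of arbitrary schemes are cyclotomic, in particular for schemes with a transitive automorphism group. To our knowledge, no scheme with a noncyclotomic character value was known, commutative or not.

**New results.** Let $A$ be a nonzero finite-dimensional unital $\mathbb Q$-algebra, and let $\operatorname{Tr}(a)$ be the trace of left multiplication by $a$. A *positive involution* on $A$ is a linear map $*$ with $a^{**}=a$, $(ab)^*=b^*a^*$, and $\operatorname{Tr}(a^*a)>0$ for $a\ne0$. Transposition is a positive involution on $\mathbb QS$ and on each of its simple factors. Our main theorem shows that these factors satisfy no other restriction.

**Theorem A.** *Let $A$ be a $\mathbb Q$-algebra of dimension $d$ with a positive involution $*$.*

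1. *There is a scheme $S$ of rank $2d+2$ with $\mathbb QS\cong A\times\mathbb Q^{d+2}$.*
2. *There is a scheme $S$ admitting a transitive metabelian group of automorphisms, with $\mathbb QS\cong A\times\mathbb Q^{s}$ for some $s$.*

*In both cases transposition corresponds to $*$ on $A$ and to the identity on the other factors.*

Recall that a *CM field* is a totally imaginary quadratic extension of a totally real number field.

**Theorem B.** *A number field is the splitting field of a commutative scheme if and only if it is Galois over $\mathbb Q$ and is totally real or CM. It is the splitting field of a symmetric scheme if and only if it is Galois over $\mathbb Q$ and totally real.*

For example, apply Theorem A to a totally real quintic field whose Galois closure has group $S_5$. The result is a symmetric scheme of rank 12 with eigenvalues that cannot be expressed by radicals. Since $S_5$ has trivial centre, Munemasa's theorem shows that the same holds for some of its Krein parameters. Part 2 of Theorem A answers the question in [7] about transitive automorphism groups.

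The schemes of Theorem A are very large. An independent construction gives a small counterexample.

**Theorem C.** *There is a symmetric scheme of rank 12 on 165 points with an eigenvalue that lies in no cyclotomic field.*

**Method and credits.** The main step, in Section 2, represents $A$ by $(0,\pm1)$-matrices with disjoint supports. We regard each matrix entry of a representation as a linear functional on $A$. Hadamard matrices let us replace two entries $v,w$ by $v+w,v-w$, and the parallelogram law shows that the only invariant of this operation is a second moment.

Section 3 turns the signed matrices into a scheme. It adapts the device of placing a Hadamard matrix at each point of a design, due to Goethals and Seidel [3] and used for Steiner frames in [2]. Section 4 proves Theorems A and B. Section 5 proves Theorem C and can be read on its own. Section 6 returns to the solvable schemes of [12].

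**Conventions.** We write $I$ and $J$ for identity and all-ones matrices. A *Hadamard order* is the order of a Hadamard matrix. Products of Hadamard orders are Hadamard orders. Paley [10] proved that $q+1$ is a Hadamard order for every prime power $q\equiv3\pmod 4$, and that $2(q+1)$ is one for every odd prime power $q$. By Dirichlet's theorem, every positive integer therefore divides a Hadamard order.

## 2. Representing an algebra by disjoint signed matrices

Fix $A$ with a positive involution. A *$*$-representation* is a unital homomorphism $\rho:A\to M_n(\mathbb Q)$ with $\rho(a^*)=\rho(a)^{\mathsf T}$.

### 2.1. Models

**Lemma 2.1.** *There are a faithful $*$-representation $\rho$ and a linear map $\tau:A\to\mathbb Q$ such that, for every $a\in A$, all diagonal entries of $\rho(a)$ equal $\tau(a)$.*

*Proof.* The symmetric form $\operatorname{Tr}(x^*y+y^*x)$ on $A$ is positive definite. For this form, the left multiplications by $a$ and $a^*$ are adjoint. Diagonalize the form over $\mathbb Q$. Every positive rational $c$ is the norm of a rational quaternion, so the forms $\langle c,c,c,c\rangle$ and $\langle1,1,1,1\rangle$ are equivalent over $\mathbb Q$. Hence $A^4$ has an orthonormal basis, and we obtain a faithful $*$-representation.

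Taking a direct sum of copies gives a faithful $*$-representation $\rho_0$ whose degree $n$ is a Hadamard order. Put $\tau(a)=n^{-1}\operatorname{tr}\rho_0(a)$.

Let $D_1,\dots,D_n$ be the diagonal matrices formed from the rows of a Hadamard matrix, and let $Z$ be the cyclic shift matrix. The $n^2$ orthogonal matrices $D_iZ^j$ form an orthonormal basis of $M_n(\mathbb Q)$ for the form $n^{-1}\operatorname{tr}(U^{\mathsf T}U')$. Let $\rho(a)$ be left multiplication by $\rho_0(a)$, written in this basis. Its diagonal entry at the basis element $U$ is $n^{-1}\operatorname{tr}(U^{\mathsf T}\rho_0(a)U)=\tau(a)$. ∎

Fix this $\tau$. A *model* is a $*$-representation $\rho$ with $\rho(a)_{ii}=\tau(a)$ for all $a$ and $i$. Direct sums of models are models.

The form $(a,b)=\tau(ab^*)$ is symmetric and positive definite, so every model is faithful. The map $*$ is an isometry of this form. Thus $A$ has an orthogonal basis
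$$1=b_0,\ b_1,\dots,b_r,\qquad b_k^*=\pm b_k,\qquad r=d-1 .$$

**Theorem 2.2.** *There are a model $\rho$ and a rational $c>0$ such that $\rho(b_k)=cH_k$ for $1\le k\le r$, where the $H_k$ are $(0,\pm1)$-matrices with zero diagonal and pairwise disjoint supports.*

The rest of this section proves Theorem 2.2. We may assume $r\ge1$.

### 2.2. Profiles

Let $W$ be the space of linear maps $v:A\to\mathbb Q$ with $v(1)=0$, and put $\bar v(a)=v(a^*)$. Let $\rho$ be a model with index set $Y$. For $i\ne j$, the *entry* $\rho_{ij}:a\mapsto\rho(a)_{ij}$ lies in $W$, and $\rho_{ji}=\overline{\rho_{ij}}$. We call the 2-subsets of $Y$ *edges*.

Two nonzero vectors $v,w\in W$ have the same *type* if $w$ is a multiple of $v$ or of $\bar v$. Let $\mathcal F$ be the $\mathbb Q$-vector space generated by symbols $[v]$, $v\in W$, subject to
$$[\bar v]=[v],\qquad [tv]=t^2[v]\quad(t\in\mathbb Q).$$
If $\bar v=tv\neq0$, then $t=\pm1$. So choosing one vector of each type gives a basis of $\mathcal F$. Let $\mathcal F_+$ be the set of nonnegative rational combinations of symbols.

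The *profile* of a model is
$$\mu(\rho)=\sum_{\{i,j\}}[\rho_{ij}]\in\mathcal F_+ ,$$
where the sum is over all edges. An element of $\mathcal F_+$ is *attainable* if it is a positive rational multiple of a profile.

We construct two operations on models. The first rescales the entries independently of each other.

**Lemma 2.3 (rescaling).** *Let $\rho$ be a model on $Y$. Assign a positive integer $m_e$ to every edge $e$, and put $m=\prod_e m_e$. Then there are an integer $L$ and a model on $Y\times\{1,\dots,L\}$ with the following properties.*

- *Its diagonal blocks are $\tau I$.*
- *For $e=\{i,j\}$, every nonzero entry of its $(i,j)$ block is $\pm(m_e/m)\rho_{ij}$, and the symbols of these entries sum to $L[\rho_{ij}]$.*

*Proof.* Put $K_1=(1)$ and
$$K_{t+1}=\begin{pmatrix}K_t&I\\ I&-K_t\end{pmatrix}.$$
This standard recursion (compare [8]) gives symmetric $(0,\pm1)$-matrices with $K_t^2=tI$.

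For an edge $e$, let $Y/e$ be the set $Y$ with the two ends of $e$ identified. Take the tensor product, indexed by $Y/e$, of copies of the real space on which $K_{m_e}$ acts. For $i\in Y$, let $U_i^{e}$ act as $K_{m_e}/\sqrt{m_e}$ in the factor belonging to $i$, and as the identity in the other factors.

If $\{i,j\}=e$, then $U_i^e(U_j^e)^{\mathsf T}=I$. For any other edge $\{i,j\}$, the nonzero entries of this product are $\pm1/m_e$. So the orthogonal matrices $U_i=\bigotimes_eU_i^e$ have the property that, for $i\neq j$, all nonzero entries of $U_iU_j^{\mathsf T}$ are $\pm m_{\{i,j\}}/m$. Let $L$ be their order.

Conjugate $\rho\otimes I$ by $\operatorname{diag}(U_i)$. The $(i,j)$ block of the result is $\rho_{ij}U_iU_j^{\mathsf T}$. It is rational, and it equals $\tau I$ when $i=j$. The last assertion holds because the squares of the entries of an orthogonal matrix of order $L$ sum to $L$. ∎

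**Lemma 2.4 (normal form).** *Let $\mu=\sum_s\alpha_s[v_s]$ be attainable, where $\alpha_s>0$ and $v_s\ne0$; types may be repeated. Then there are a model $\rho$, a rational $c>0$, and a partition of the edges with nonzero entries into sets $E_s$, such that:*

- *the sizes $|E_s|$ are proportional to the $\alpha_s$;*
- *every edge in $E_s$ has an orientation $(i,j)$ with $\rho_{ij}=\pm cv_s$.*

*Proof.* Take a model with profile $\gamma\mu$, where $\gamma>0$. The term $\alpha_s[v_s]$ is a rational fraction $\theta_s$ of the component of $\mu$ of its type. The fractions belonging to any one type sum to 1.

Take the direct sum of $N$ copies of the model, where all $N\theta_s$ are integers. For each original edge with a nonzero entry, distribute its $N$ copies among the indices $s$ of its type, giving $N\theta_s$ copies to $s$. The edges given to $s$ then contribute $N\gamma\alpha_s[v_s]$ to the profile.

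An edge $e$ given to $s$ has an orientation with entry $\pm t_ev_s$, for some rational $t_e>0$. Choose a rational $c_0>0$ such that all $m_e=c_0/t_e$ are integers. Put $m_e=1$ for edges with entry zero. Apply Lemma 2.3, and put $c=c_0/m$.

Let $E_s$ consist of the new edges with nonzero entries that lie over edges given to $s$. Suitably oriented, they have entries $\pm cv_s$. Summing their symbols gives $|E_s|c^2=LN\gamma\alpha_s$. ∎

The second operation takes sums and differences of entries. It rests on the fact that any two columns of a Hadamard matrix agree in exactly half of the rows.

**Lemma 2.5 (mixing).** *Let $\rho$ be a model on $Y$, and let $P$ be the set of ordered pairs of distinct elements of $Y$. Let $\pi$ be a permutation of $P$ with $\pi^2=1$ that commutes with reversal of pairs. Then*
$$\sum_{f\in P}\bigl([\rho_f+\rho_{\pi f}]+[\rho_f-\rho_{\pi f}]\bigr)$$
*is attainable.*

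*Proof.* This is clear for $\pi=1$, so assume $\pi\neq1$. Let $T=\operatorname{Sym}(Y)$ and write $t(i,j)=(t(i),t(j))$ for $t\in T$. Let $E$ be the set of edges, and let $E(i)$ be the set of edges containing $i$.

*Step 1: an involution for each edge.* Let $e=\{i,j\}$. The fibres of the map $T\to P$, $t\mapsto t(i,j)$, all have the same size. So there is a permutation $\sigma_e$ of the set $T$, of order 2, with
$$(\sigma_et)(i,j)=\pi\bigl(t(i,j)\bigr)\qquad(t\in T).\tag{1}$$
Since $\pi$ commutes with reversal, (1) also holds with $i$ and $j$ interchanged.

*Step 2: a finite group.* In the direct product of copies of $\operatorname{Sym}(T)$ indexed by the subsets $F\subseteq E$, define elements $s_e$ of order 2 by
$$s_e^F=\begin{cases}\sigma_e&\text{if }e\in F,\\ 1&\text{if }e\notin F.\end{cases}$$
Let $\Gamma=\langle s_e:e\in E\rangle$ and $\Gamma_i=\langle s_e:e\in E(i)\rangle$.

Every $g\in\Gamma_i$ satisfies $g^F=g^{F\cap E(i)}$ for all $F$, because the generators do. So if $e=\{i,j\}$ and $g\in\Gamma_i\cap\Gamma_j$, then $g^F=g^{F\cap\{e\}}$ for all $F$. Also $g^{\varnothing}=1$ and $g^{\{e\}}\in\{1,\sigma_e\}$. Hence $\Gamma_i\cap\Gamma_j=\{1,s_e\}$.

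Choose a Hadamard order $h$ divisible by $|\Gamma|$, and cyclic groups $C_i$ of order $h/|\Gamma_i|$. Put $G=\Gamma\times\prod_{i\in Y}C_i$ and $G_i=\Gamma_i\times C_i\le G$. Then
$$|G_i|=h,\qquad G_i\cap G_j=\{1,s_{\{i,j\}}\}\quad(i\ne j).\tag{2}$$

The group $G$ acts on $T$ through the coordinate $F=E$ of $\Gamma$, so that $s_e$ acts as $\sigma_e$. The diagonal action of $G$ on $\Omega=G\times T$ is free. Write $t_\omega$ for the second coordinate of $\omega\in\Omega$.

*Step 3: the new model.* Take the direct sum, over $\omega\in\Omega$, of copies of $\rho$ relabelled by $t_\omega$. This is a model on $Y\times\Omega$. Its $(i,j)$ block is the diagonal matrix with entries $\rho_{t_\omega(i,j)}$.

Let $U_i$ be an $\Omega\times\Omega$ matrix that is block diagonal with respect to the $G_i$-orbits, each block being $h^{-1/2}$ times a Hadamard matrix. Conjugate the model by the orthogonal matrix $\operatorname{diag}(U_i)$. The result is rational and has diagonal blocks $\tau I$, so it is a model. For an edge $e=\{i,j\}$, its entry at $((i,x),(j,y))$ is
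$$\sum_{\omega\in G_ix\,\cap\, G_jy}U_i(x,\omega)\,U_j(y,\omega)\,\rho_{t_\omega(i,j)}.$$

By (2) and freeness, the intersection is either empty or a pair $\{\omega,s_e\omega\}$. Fix such a pair and put $f=t_\omega(i,j)$. The pair arises for exactly the $h^2$ choices of $x\in G_i\omega$ and $y\in G_j\omega$. By (1), the corresponding entries are
$$\pm h^{-1}\bigl(\rho_f+\xi(x)\eta(y)\,\rho_{\pi f}\bigr),$$
where $\xi(x)=hU_i(x,\omega)U_i(x,s_e\omega)$ and $\eta(y)=hU_j(y,\omega)U_j(y,s_e\omega)$.

The functions $\xi$ and $\eta$ take values $\pm1$. Each has sum zero, by orthogonality of columns. So each sign of $\xi(x)\eta(y)$ occurs $h^2/2$ times, and the pair contributes
$$\tfrac12\bigl([\rho_f+\rho_{\pi f}]+[\rho_f-\rho_{\pi f}]\bigr)$$
to the profile. As $\omega$ runs over $\Omega$, the pair $t_\omega(i,j)$ takes every value in $P$ equally often. The lemma follows. ∎

### 2.3. Parallelogram moves

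A *move* on $\mathcal F_+$ is a replacement
$$\kappa+2\varepsilon\bigl([v]+[w]\bigr)\ \longmapsto\ \kappa+\varepsilon\bigl([v+w]+[v-w]\bigr),\tag{3}$$
where $\kappa\in\mathcal F_+$, $v,w\in W$, and $\varepsilon>0$ is rational. It is undone by the move with data $v+w$, $v-w$, $\varepsilon/2$.

Write $\mu\sim\nu$ if finitely many moves take $\mu$ to $\nu$. This is an equivalence relation. It is compatible with addition and with multiplication by positive rationals.

**Lemma 2.6.** *If $\mu$ is attainable and $\mu\sim\nu$, then $\nu$ is attainable.*

*Proof.* It suffices to treat one move (3). If $v$ or $w$ is zero, the move changes nothing. Otherwise apply Lemma 2.4 to $\mu$ with $v_1=v$, $v_2=w$ and $\alpha_1=\alpha_2=2\varepsilon$, the other terms coming from $\kappa$. Then $|E_1|=|E_2|$.

Orient the edges as in that lemma, and match $E_1$ with $E_2$. Let $\pi$ exchange matched oriented edges, exchange their reversals, and fix all other pairs.

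Now apply Lemma 2.5, and divide its sum by 8. An unmatched edge $\{i,j\}$ contributes $[\rho_{ij}]$, as before. A matched pair of edges contributes $\frac12c^2([v+w]+[v-w])$ in place of $c^2([v]+[w])$. So the result is a positive multiple of $\nu$. ∎

Define the *moment map* $\mathsf M:\mathcal F\to W\otimes W$ to be the linear map with
$$\mathsf M[v]=\tfrac12(v\otimes v+\bar v\otimes\bar v).$$
We view its values as symmetric bilinear forms on $\ker\tau$, whose dual space is $W$.

**Lemma 2.7.** *Let $\mu,\nu\in\mathcal F_+$. If $\mathsf M\mu=\mathsf M\nu$ and this form is positive definite, then $\mu\sim\nu$.*

*Proof.* Put $R(v,w)=[v+w]+[v-w]-2[v]-2[w]$. These elements lie in $\ker\mathsf M$.

*Step 1: the $R(v,w)$ span $\ker\mathsf M$.* Let $\varphi$ be a linear functional on $\mathcal F$ that vanishes on all $R(v,w)$. Then $v\mapsto\varphi[v]$ satisfies the parallelogram law. By polarization, $\varphi[v]=B(v,v)$ for a symmetric biadditive form $B$, which is automatically $\mathbb Q$-bilinear. Since $[v]=[\bar v]$, we have $\varphi[v]=\frac12(B(v,v)+B(\bar v,\bar v))$. So $\varphi$ factors through $\mathsf M$, which proves the claim.

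*Step 2: equivalence after adding a fixed element.* We have $-R(v,w)=\frac12R(v+w,v-w)$. By Step 1, we can therefore write $\nu-\mu=\sum_s\varepsilon_sR(v_s,w_s)$ with all $\varepsilon_s>0$. Put $\beta=\sum_s2\varepsilon_s([v_s]+[w_s])$. Applying one move to each term of $\beta$ gives $\mu+\beta\sim\nu+\beta$. Repeating this gives
$$N\mu+\beta\sim N\nu+\beta\qquad(N=1,2,\dots).\tag{4}$$

*Step 3: producing $\beta$.* Let $W'$ be the set of $v\in W$ such that $\mu\sim\kappa+\varepsilon[v]$ for some $\kappa\in\mathcal F_+$ and some $\varepsilon>0$. It is closed under scalar multiplication and under $v\mapsto\bar v$.

If $v,w\in W'$, averaging the two equivalences gives $\mu\sim\kappa+2\varepsilon([v]+[w])$ for suitable $\kappa$ and $\varepsilon$. One move then shows that $v+w\in W'$. So $W'$ is a subspace.

It contains $v$ and $\bar v$ whenever $[v]$ occurs in $\mu$. These vectors span $W$, because $\mathsf M\mu$ is positive definite. Thus $W'=W$. Averaging over the finitely many vectors that occur in $\beta$, we find $N$ and $\kappa\in\mathcal F_+$ with $N\mu\sim\beta+\kappa$.

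*Step 4.* By (4),
$$2N\mu\ \sim\ N\mu+\beta+\kappa\ \sim\ N\nu+\beta+\kappa\ \sim\ N\nu+N\mu .$$
Hence $2\mu\sim\mu+\nu$. By symmetry $2\nu\sim\mu+\nu$, and so $\mu\sim\nu$. ∎

*Proof of Theorem 2.2.* Let $\rho$ be a model of degree $n$, which exists by Lemma 2.1. For $a,b\in\ker\tau$, the matrices $\rho(a)$ and $\rho(b)$ have zero diagonal. Therefore
$$(\mathsf M\mu(\rho))(a,b)=\tfrac12\operatorname{tr}\bigl(\rho(a)\rho(b)^{\mathsf T}\bigr)=\tfrac n2\,(a,b).$$

Let $f_0,\dots,f_r$ be the basis dual to $b_0,\dots,b_r$. For $k\ge1$ we have $f_k\in W$ and $\bar f_k=\pm f_k$. Put
$$\nu=\frac n2\sum_{k=1}^r(b_k,b_k)\,[f_k].$$
Since $b_1,\dots,b_r$ is an orthogonal basis of $\ker\tau$, we have $\mathsf M\nu=\mathsf M\mu(\rho)$. By Lemmas 2.7 and 2.6, $\nu$ is attainable. By Lemma 2.4, there is a model in which every nonzero off-diagonal entry is one of $\pm cf_1,\dots,\pm cf_r$. This is the required model. ∎

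## 3. From signed matrices to schemes

Let $\rho$, $c$ and $H_1,\dots,H_r$ be as in Theorem 2.2, with index set $Y$ of size $n$. Each $H_k$ is nonzero and satisfies $H_k^{\mathsf T}=\pm H_k$.

### 3.1. Parameters

Choose a Hadamard order $h\ge4$ divisible by $n$. Choose $u$ so large that $q=3^{2^u}$ exceeds $(2^uh)^3$. Replacing $\rho$ by a direct sum of copies, we may assume $n=2^uh$. Then $q>n^3$, and
$$m:=\frac{n(q-1)}2=h\prod_{j=0}^{u-1}2\bigl(3^{2^j}+1\bigr)$$
is a Hadamard order, by Paley's theorem.

### 3.2. The base

Let $V=\mathbb F_q^2$. A *direction* is a one-dimensional subspace of $V$.

Since $q>n^3$, we can greedily choose distinct $t_i\in\mathbb F_q$, $i\in Y$, such that the sums $t_i+t_j$ are distinct for distinct edges $\{i,j\}$. Indeed, each new element only has to avoid the values $t_i+t_j-t_l$ formed from earlier ones. Put $a_i=(t_i,t_i^2)$. The vector $a_j-a_i$ has slope $t_i+t_j$, so distinct edges give distinct directions.

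For $1\le k\le r$, let $\Delta_k$ be the set of directions of the vectors $a_j-a_i$ with $H_k(i,j)\ne0$. Let $\Delta_0$ be the set of remaining directions; it contains the vertical one. The sets $\Delta_0,\dots,\Delta_r$ are nonempty and partition the directions.

Let $B_k$ be the adjacency matrix of the graph on $V$ that joins distinct points whose difference has its direction in $\Delta_k$. Put
$$\mathcal B=\operatorname{span}_{\mathbb Q}(I,B_0,\dots,B_r).$$

We recall why $\mathcal B$ is an algebra isomorphic to $\mathbb Q^{r+2}$. For a direction $\delta$, let $L_\delta$ be the matrix of the relation $p'-p\in\delta$. Then $L_\delta^2=qL_\delta$, and $L_\delta L_{\delta'}=J$ for $\delta\ne\delta'$. So $J/q^2$ and the $r+1$ matrices
$$\Pi_k=\sum_{\delta\in\Delta_k}\bigl(L_\delta/q-J/q^2\bigr)$$
are orthogonal idempotents with sum $I$. Moreover $B_k=q\Pi_k+|\Delta_k|(J/q-I)$. Comparing dimensions shows that these idempotents span $\mathcal B$.

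### 3.3. The fibre

Let $\Lambda$ be a set of representatives for $\mathbb F_q^\times/\{\pm1\}$, so that $|Y\times\Lambda|=m$. Let $C\subseteq\{\pm1\}^{Y\times\Lambda}$ be one of the following sets:

- **(a)** the rows of a Hadamard matrix of order $m$, together with their negatives;
- **(b)** the whole cube $\{\pm1\}^{Y\times\Lambda}$.

Classify pairs $x,y\in C$ by their inner product $x\cdot y$. This gives a symmetric scheme on $C$ with rational eigenvalues; let $\ell$ be its rank. In case (a) it is the scheme of the complete multipartite graph $K_{2,\dots,2}$, and $\ell=3$. In case (b) it is the binary Hamming scheme, and $\ell=m+1$.

Let $F$ be the matrix whose rows are the vectors of $C$. In both cases $F^{\mathsf T}F=|C|I$ and $JF=0$, and the columns of $F$ span one of the eigenspaces of the scheme. So we can number the primitive idempotents $e_0,\dots,e_{\ell-1}$ in such a way that
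$$e_0=J/|C|,\qquad e_1=FF^{\mathsf T}/|C| .$$

### 3.4. The scheme

Put $X=V\times C$. Classify the pairs $((p,x),(p',y))\in X\times X$ as follows.

1. If $p=p'$, classify the pair by $x\cdot y$. This gives $\ell$ relations, one of which is the diagonal.
2. If $p'-p$ is nonzero with direction in $\Delta_0$, put the pair in $R_0$.
3. Suppose $p'-p$ is nonzero with direction in $\Delta_k$, where $k\ge1$. There is a unique triple $(i,j,\lambda)\in Y\times Y\times\Lambda$ with $p'-p=\lambda(a_j-a_i)$. Put the pair in $R_k^+$ or $R_k^-$ according to the sign of
$$H_k(i,j)\,x_{i,\lambda}\,y_{j,\lambda}.\tag{5}$$

The triple in item 3 is unique because the direction determines $\{i,j\}$, and exactly one of $\pm\lambda$ lies in $\Lambda$. Both signs occur in (5), since $C=-C$. So we have a partition $S$ of $X\times X$ into $\ell+1+2r$ nonempty relations.

Transposition fixes $R_k^+$ and $R_k^-$ if $H_k$ is symmetric, and exchanges them if $H_k$ is skew-symmetric. It fixes all other relations.

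**Proposition 3.1.** *$S$ is an association scheme, and $\mathbb QS\cong A\times\mathbb Q^{r+\ell}$. Transposition corresponds to $*$ on $A$ and to the identity on the other factors.*

*Proof.* Define a matrix $\Phi$ with rows indexed by $X$ and columns indexed by $V\times\Lambda\times Y$:
$$\Phi_{(p,x),(z,\lambda,i)}=\begin{cases}x_{i,\lambda}&\text{if }p=z+\lambda a_i,\\0&\text{otherwise.}\end{cases}$$
Under the relabelling $(z,\lambda,i)\mapsto(z+\lambda a_i,(i,\lambda))$ of its columns, $\Phi$ becomes $I_V\otimes F$. Hence
$$\Phi^{\mathsf T}\Phi=|C|\,I,\qquad \Phi\Phi^{\mathsf T}=|C|\,I_V\otimes e_1 .$$
It follows that
$$\Theta(a)=|C|^{-1}\,\Phi\,\bigl(I_{V\times\Lambda}\otimes\rho(a)\bigr)\,\Phi^{\mathsf T}$$
is an injective, linear and multiplicative map on $A$. It satisfies $\Theta(a^*)=\Theta(a)^{\mathsf T}$ and $\Theta(1)=I_V\otimes e_1$.

For $k\geq1$, the entry of $\Phi(I\otimes H_k)\Phi^{\mathsf T}$ at $((p,x),(p',y))$ is
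$$\sum H_k(i,j)\,x_{i,\lambda}\,y_{j,\lambda},$$
summed over all $(z,\lambda,i,j)$ with $p=z+\lambda a_i$ and $p'=z+\lambda a_j$. Since $H_k$ has zero diagonal, the sum vanishes unless $p'-p$ is nonzero with direction in $\Delta_k$. In that case it consists of the single term (5).

Identifying relations with their adjacency matrices, we obtain
$$R_k^+-R_k^-=\frac{|C|}{c}\,\Theta(b_k),\qquad R_k^++R_k^-=B_k\otimes J,\qquad R_0=B_0\otimes J .$$
The relations in item 1 have the same span as the matrices $I_V\otimes e_j$. So the span of all the adjacency matrices is
$$(\mathcal B\otimes e_0)\ \oplus\ \Theta(A)\ \oplus\ \bigoplus_{j=2}^{\ell-1}\mathbb Q\,(I_V\otimes e_j).$$

Each summand is an algebra, and their identity elements are the mutually orthogonal idempotents $I_V\otimes e_j$. So the span is an algebra isomorphic to $\mathbb Q^{r+2}\times A\times\mathbb Q^{\ell-2}$. All summands other than $\Theta(A)$ consist of symmetric matrices. ∎

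## 4. Proofs of Theorems A and B

*Proof of Theorem A.* In case (a), Proposition 3.1 gives a scheme of rank $2r+4=2d+2$ with algebra $A\times\mathbb Q^{d+2}$. This proves part 1.

For part 2, use case (b). The translations $(p,x)\mapsto(p+z,x)$, $z\in V$, preserve all relations.

For $(z,\lambda)\in V\times\Lambda$, define a permutation $g_{z,\lambda}$ of $X$ as follows. For each $i\in Y$, it negates the coordinate $(i,\lambda)$ in the fibre over $z+\lambda a_i$. It changes nothing else.

This permutation preserves inner products within fibres. In any expression (5) it negates both of the coordinates that appear or neither, because the triple $(i,j,\lambda)$ used there satisfies $p-\lambda a_i=p'-\lambda a_j$. So $g_{z,\lambda}$ is an automorphism of $S$.

The $g_{z,\lambda}$ generate an abelian group that is normalized by the translations. This group is transitive on each fibre, because $g_{p-\lambda a_i,\lambda}$ negates just the coordinate $(i,\lambda)$ in the fibre over $p$. Together with the translations, it generates a transitive metabelian group. ∎

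*Proof of Theorem B.* The necessity of the conditions is well known, and we recall the argument. Let $K$ be the splitting field of a commutative scheme $S$. It is generated by the roots of rational polynomials, so it is Galois over $\mathbb Q$.

Every algebra homomorphism $\chi:\mathbb QS\to K$ satisfies $\overline{\chi(a)}=\chi(a^{\mathsf T})$. Apply this to $\chi$ and to $\sigma\circ\chi$, where $\sigma\in\operatorname{Gal}(K/\mathbb Q)$. It follows that $\sigma$ commutes with complex conjugation. Hence $K$ is totally real or CM. If $S$ is symmetric, then $K$ is real, and so totally real.

Conversely, let $K$ be Galois and totally real or CM. Complex conjugation commutes with every embedding $\sigma:K\to\mathbb C$. So it is a positive involution, because $\operatorname{Tr}(\bar aa)=\sum_\sigma|\sigma(a)|^2$.

Theorem A gives a scheme with $\mathbb QS\cong K\times\mathbb Q^{d+2}$. This scheme is commutative. Its splitting field is generated by the conjugates of $K$, and so equals $K$. If $K$ is totally real, transposition is the identity on $\mathbb QS$, and $S$ is symmetric. ∎

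## 5. A counterexample on 165 points

Let $X=\mathbb Z_3\times\mathbb F_{11}\times\mathbb Z_5$. Define $\log:\mathbb F_{11}^\times\to\mathbb Z_5$ by $\log 2^k=k\bmod5$, and put $(w_0,w_1,w_2)=(1,1,3)$. For $c\in\mathbb Z_5$, define relations on pairs $((i,x,a),(i',y,b))$ by the following table.

| Relation | Conditions |
|---|---|
| $P_c$ | $i'=i,\quad y=x,\quad b-a=c$ |
| $Q_c$ | $i'=i,\quad y\ne x,\quad b-a=c$ |
| $R_c$ | $i'=i+1,\quad y\ne x,\quad b-a=c+w_i\log(y-x)$ |
| $T$ | $i'=i+1,\quad y=x$ |

Together with the transposes of the $R_c$ and of $T$, these form a partition of $X\times X$ into 22 relations.

Let $\zeta=e^{2\pi\sqrt{-1}/5}$ and $\chi(x)=\zeta^{\log x}$, with $\chi(0)=0$. This is a multiplicative character of order 5, and $\chi(-1)=1$. Let $g(\psi)$ denote the Gauss sum of a multiplicative character $\psi$. Consider the Jacobi sum
$$j=\sum_x\chi(x)\chi(1-x)=2+4\zeta+\zeta^3+2\zeta^4 .$$
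We use the following standard facts [11, Chapter 8]. We have $|g(\psi)|^2=11$ for $\psi\neq1$, and
$$g(\chi)^2=j\,g(\chi^2),\qquad g(\chi^2)g(\chi^3)=11,\qquad j\bar j=11 .$$

**The partition is a commutative scheme.** The space $\mathbb C^X$ is the orthogonal sum, over $s\in\mathbb Z_5$, of the spaces of functions $f(i,x)\zeta^{sa}$. Each summand is invariant under all 22 adjacency matrices. Identify it with $\mathbb C^3\otimes\mathbb C^{11}$.

For $s=0$, all the matrices act as elements of the commutative algebra $\mathcal A_0=\mathbb C[Z]\otimes\operatorname{span}(I,J)$, where $Z$ is the cyclic shift of order 3. This algebra has dimension 6.

For $s\ne0$, the matrices $P_c$, $Q_c$, $R_c$, $T$ act respectively as
$$\zeta^{sc}I,\qquad\zeta^{sc}I_3\otimes(J-I),\qquad\zeta^{sc}U_s,\qquad0 .$$
Here $U_s$ has $(i,i+1)$ block $\bigl(\psi_i(y-x)\bigr)_{x,y}$, where $\psi_i=\chi^{sw_i}\neq1$. Its other blocks are zero.

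The matrix $\bigl(\psi_i(y-x)\bigr)$ kills the constant functions. For $t\ne0$, it multiplies the additive character $\phi_t(x)=e^{2\pi\sqrt{-1}\,tx/11}$ by $\overline{\psi_i(t)}\,g(\psi_i)$. So on $\mathbb C^3\otimes\phi_t$, the matrix $U_s$ is a weighted cyclic shift with weights of absolute value $\sqrt{11}$.

Since $\psi_0\psi_1\psi_2=1$, the product of the three weights is $\gamma_s=g(\chi^s)^2g(\chi^{3s})$, independently of $t$. With $\Pi=I_3\otimes(I-J/11)$, we obtain
$$U_s\Pi=\Pi U_s=U_s,\qquad U_sU_s^*=U_s^*U_s=11\,\Pi,\qquad U_s^2=\frac{\gamma_s}{11}\,U_s^*.$$
Thus $\mathcal A_s=\operatorname{span}(I,\Pi,U_s,U_s^*)$ is a commutative algebra.

The 22 linearly independent adjacency matrices lie in $\bigoplus_s\mathcal A_s$, which has dimension at most $6+4\cdot4=22$. So they span this algebra, and they form a commutative scheme. Merging each relation with its transpose gives a symmetric scheme of rank $3+3+5+1=12$.

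**A noncyclotomic eigenvalue.** We have $U_1^3=\gamma_1\Pi$ and $\gamma_1=11j$. So $R_0$ has an eigenvalue $\theta$ with $\theta^3=11j$ and $\theta\bar\theta=11$. Therefore the symmetric relation $R_0\cup R_0^{\mathsf T}$ has the eigenvalue $\alpha=\theta+11/\theta$. It satisfies
$$\alpha^3-33\alpha=11(j+\bar j)=\tfrac{11}{2}\bigl(1+5\sqrt5\bigr).$$

Let $K=\mathbb Q(\zeta)$. The prime 11 is unramified in $K$, and $j\bar j=11$. So $11j$ has valuation 1 or 2 at each prime above 11, and it is not a cube in $K$. Hence $x^3-11j$ is irreducible over $K$.

Let $\mathbb Q^{\rm ab}$ be the union of all cyclotomic fields, and suppose that $\alpha\in\mathbb Q^{\rm ab}$. Then $\theta$ has degree at most 2 over $\mathbb Q^{\rm ab}$. So the cubic $x^3-11j$ is reducible over $\mathbb Q^{\rm ab}$, and it has a root $\theta'$ there.

The cubic extension $K(\theta')/K$ is then normal, so it contains a primitive cube root of unity. This is impossible, since such a root has degree 2 over $K$. Theorem C follows. ∎

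## 6. Solvable schemes and open cases

Vasil'ev and Zieschang [12] call a scheme $S$ *solvable* if it has a chain of closed subsets $\{1\}=T_0\subset\dots\subset T_n=S$ in which each $T_{i-1}$ is strongly normal and of prime index in $T_i$. For these schemes an arithmetic restriction does hold. The argument is standard Clifford theory; compare [4].

**Proposition 6.1.** *The character values of a solvable scheme are expressible by radicals.*

*Proof.* Let $K$ be the field of all complex numbers expressible by radicals over $\mathbb Q$. We show by induction that the semisimple algebra $B=KT_i$ is split over $K$.

The quotient of $T_i$ by $T_{i-1}$ is a group of prime order $p$. So $B=\bigoplus_{g\in\mathbb Z_p}B_g$ is graded, with $B_0=KT_{i-1}$. Let $e$ be a primitive idempotent of $B_0$. By induction, $eB_0e=Ke$.

The matrix trace form is nondegenerate on $B$, and hence on $eBe$. The trace vanishes on $B_g$ for $g\ne0$. So for each nonzero $x\in eB_ge$ there is $y\in eB_{-g}e$ with $xy\in K^\times e$. Thus $x$ is invertible in $eBe$. It follows that $eBe$ is isomorphic to $K$ or to $K[x]/(x^p-c)\cong K^p$, with $c\ne0$.

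Every simple $B$-module $M$ has $eM\neq0$ for some such $e$. Then $eM$ is a simple $eBe$-module, and $\operatorname{End}_B(M)$ embeds in $\operatorname{End}_{eBe}(eM)=K$. So $B$ is split. ∎

Thus the nonsolvable Galois groups supplied by Theorem B cannot occur for solvable schemes.

All the schemes constructed in this paper are imprimitive. Our methods do not settle Norton's question for primitive schemes. In particular, they do not settle it for schemes of prime order, where a positive answer would determine all character tables, by a theorem of Hanaki and Uno [5].

## References

1. E. Bannai and T. Ito, *Algebraic Combinatorics I: Association Schemes*, Benjamin/Cummings, 1984.
2. M. Fickus, D. G. Mixon and J. C. Tremain, Steiner equiangular tight frames, *Linear Algebra Appl.* 436 (2012), 1014–1027.
3. J.-M. Goethals and J. J. Seidel, Strongly regular graphs derived from combinatorial designs, *Canad. J. Math.* 22 (1970), 597–614.
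4. A. Hanaki, Clifford theory for association schemes, *J. Algebra* 321 (2009), 1686–1695.
5. A. Hanaki and K. Uno, Algebraic structure of association schemes of prime order, *J. Algebraic Combin.* 23 (2006), 189–195.
6. A. Herman and R. Maleki, The search for small association schemes with noncyclotomic eigenvalues, *Ars Math. Contemp.* 23 (2023), #P3.02; arXiv:2110.07071.
7. A. Herman and R. Maleki, Applications of the isolating fusion algorithm to table algebras and association schemes, arXiv:2205.01810.
8. H. Huang, Induced subgraphs of hypercubes and a proof of the Sensitivity Conjecture, *Ann. of Math.* 190 (2019), 949–955.
9. A. Munemasa, Splitting fields of association schemes, *J. Combin. Theory Ser. A* 57 (1991), 157–161.
10. R. E. A. C. Paley, On orthogonal matrices, *J. Math. Phys.* 12 (1933), 311–320.
11. K. Ireland and M. Rosen, *A Classical Introduction to Modern Number Theory*, 2nd ed., Springer, 1990.
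12. A. Vasil'ev and P.-H. Zieschang, Solvable hypergroups and a generalization of Hall's theorems on finite solvable groups to association schemes, arXiv preprint, 2019.
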